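\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=3.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\midp}{mid}

\title{\textbf{Distortion Lower Bounds for the Rank Metric using the Geometry of Subspaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the rank metric is not universal: over every field, there are finite metric spaces that cannot be represented with bounded distortion by ranks of differences of matrices, however large the matrices are. In characteristic zero we determine the worst distortion of an $n$-point space, which is $\Theta(\log n)$. This follows from a Poincar\'e inequality for ranks that holds on every expander. That inequality is false in positive characteristic. A second inequality, valid over all fields, gives the lower bound $\Omega(\sqrt{\log n/\log\log n})$ and determines the distortion of $\ell_p^d$ up to an absolute constant.
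\end{abstract}

\section{Introduction}

The rank distance between two matrices $A,B$ over a field $\F$ is $\rk(A-B)$. It is used in coding theory \cite{de78,ga85}, in network coding through the closely related subspace distance \cite{ko08}, and in the approximation of groups \cite{ar17}. Diagonal matrices show that it contains every binary Hamming space. By Bourgain's theorem \cite{bo85}, every metric space with $n$ points therefore embeds into the rank metric with distortion $O(\log n)$.

The \emph{universality problem} asks whether non-diagonal matrices, of unrestricted size, can bring this distortion down to a constant. As we recall it, the question goes back to Eppstein and is recorded in Naor's survey \cite{na18}. Counting arguments in the style of Matou\v{s}ek \cite{ma96}, carried out for the rank metric by Eskenazis, show that the matrices must sometimes be large. (These attributions are from memory, and no proof below depends on them.) Counting says nothing once the size of the matrices is free, and we know of no earlier unbounded lower bound in that setting.

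We answer the question in the negative over every field. Let $R_\F(n)$ be the largest distortion required by a metric space with $n$ points. We prove that
\[
R_\F(n)=\Theta(\log n)\ \text{ if }\operatorname{char}\F=0,
\qquad
R_\F(n)=\Omega\left(\sqrt{\frac{\log n}{\log\log n}}\right)\ \text{ for every }\F,
\]
with absolute implied constants. So for real or complex matrices nothing is gained in the worst case, beyond a constant factor, by leaving the diagonal. In positive characteristic we do not determine the order of $R_\F(n)$.

Section \ref{sec:prelim} fixes the notation and lists the standard facts that we use.

Section \ref{sec:heart} proves the main inequality in characteristic zero (Theorem \ref{thm:poincare}).

Section \ref{sec:expanders} applies it to expander graphs and obtains the order of $R_\F(n)$ (Theorem \ref{thm:char0}).

Section \ref{sec:tori} treats arbitrary fields by a different argument (Theorem \ref{thm:allfields}).

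Section \ref{sec:comparison} relates the results and methods to earlier work. It also shows, using Reed--Solomon syndromes, why two arguments are needed.

Section \ref{sec:conclusions} states what remains open.

\section{Preliminaries}\label{sec:prelim}

All vector spaces have finite dimension, and $[j]=\{1,\dots,j\}$. The symbol $\E_x$ denotes the average over a uniform element $x$ of a finite set, and $\E_{x,y}$ the average over two independent such elements.

\subsection{Matrices and subspaces}

The \textbf{subspace distance} between subspaces $U,W$ of a vector space $V$ is
\[
\rho(U,W)=\dim U+\dim W-2\dim(U\cap W).
\]
It is a metric, and it is unchanged when both subspaces are replaced by their annihilators in $V^*$ (see \cite{ko08}). To $A\in\F^{N\times N}$ we attach its graph $\Gamma_A=\{(v,Av):v\in\F^N\}$. Since $\Gamma_A\cap\Gamma_B\cong\ker(A-B)$, we have
\begin{equation}\label{eq:graph}
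\rho(\Gamma_A,\Gamma_B)=2\rk(A-B).
\end{equation}
Hence every homogeneous linear inequality between subspace distances also holds for rank distances.

Let $e=(e_1,\dots,e_N)$ be an ordered basis of $V$, and put $E_j=\spn(e_1,\dots,e_j)$ and $E_0=0$. The \textbf{pivot} of a nonzero vector is the index of its last nonzero coordinate. Write $I_e(U)$ for the set of pivots of the nonzero vectors of $U$.

\begin{lemma}\label{lem:pivot}
Let $U,W$ be subspaces of $V$.
\begin{enumerate}
\item $|I_e(U)\cap[j]|=\dim(U\cap E_j)$ for all $j$. In particular $|I_e(U)|=\dim U$.
\item The projection of $U$ to the coordinates in $I_e(U)$ is bijective.
\item $|I_e(U)\cap I_e(W)|\ge\dim(U\cap W)$. Equality holds if one of $U,W$ contains the other, or if one of them is some $E_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The quotient $(U\cap E_j)/(U\cap E_{j-1})$ has dimension $1$ if $j\in I_e(U)$ and $0$ otherwise, which gives (1). A nonzero vector of $U$ is nonzero at its pivot, so the projection in (2) is injective, and the dimensions agree. Finally, $I_e$ preserves inclusions, so (3) follows from (1).
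\end{proof}

\subsection{Distortion and expanders}

\begin{definition}
Let $(M,d)$ be a finite metric space. Its \textbf{rank distortion} $c_\F(M)$ is the infimum of all $\alpha\ge1$ for which there are $N\ge1$, $s>0$ and $f:M\to\F^{N\times N}$ with
\[
s\,d(x,y)\le\rk(f(x)-f(y))\le\alpha s\,d(x,y)\qquad\text{for all }x,y\in M.
\]
For an infinite space, $c_\F$ is the supremum over its finite subsets. We put $R_\F(n)=\sup\{c_\F(M):|M|\le n\}$.
\end{definition}

Rectangular matrices give the same notion, since they can be padded with zeros.

\begin{proposition}\label{prop:l1}
If a finite metric space $M$ embeds into $\ell_1$ with distortion $\alpha$, then $c_\F(M)\le\alpha$ for every field $\F$.
\end{proposition}

\begin{proof}
After truncating, translating, scaling and rounding, we may assume that the image lies in $\{0,\dots,L\}^k$, at an arbitrarily small cost in distortion. Write each coordinate in unary, and place the resulting binary word on the diagonal of a matrix. Then rank distance equals $\ell_1$ distance.
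\end{proof}

\begin{theorem}[Bourgain \cite{bo85}, see also \cite{li95}]\label{thm:bourgain}
Every metric space with $n$ points embeds into $\ell_1$ with distortion $O(\log n)$. Consequently $R_\F(n)=O(\log n)$.
\end{theorem}

Let $K$ be a symmetric stochastic matrix indexed by a finite set $X$. Its \textbf{spectral gap} is $\gamma=1-\lambda_2$, where $\lambda_2$ is its second largest eigenvalue. We write $\E_{x\sim y}$ for the average in which $x$ is uniform and $y$ is then chosen with probability $K(x,y)$. If $\gamma>0$, expanding in eigenvectors of $K$ shows that vectors $v_x$ in a Euclidean space, with mean $\bar v$, satisfy
\begin{equation}\label{eq:hilbert}
\E_x\|v_x-\bar v\|^2\le\frac1{2\gamma}\,\E_{x\sim y}\|v_x-v_y\|^2 .
\end{equation}
For a regular graph, $K$ is the normalized adjacency matrix.

\begin{theorem}[see \cite{ho06}]\label{thm:expanders}
There is $\gamma_0>0$ such that, for every sufficiently large even $n$, some $3$-regular graph on $n$ vertices has spectral gap at least $\gamma_0$.
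\end{theorem}

\section{Bounding Rank Distances Using Orthogonal Projections}\label{sec:heart}

The aim of this section is an analogue of \eqref{eq:hilbert} for subspaces, with a constant that does not depend on the dimension.

\begin{theorem}\label{thm:poincare}
Let $\F$ have characteristic zero, and let $K$ be a symmetric stochastic matrix on $X$ with spectral gap $\gamma>0$. For every $N$ and every family $(U_x)_{x\in X}$ of subspaces of $\F^N$,
\[
\E_{x,y}\,\rho(U_x,U_y)\le\frac2\gamma\,\E_{x\sim y}\,\rho(U_x,U_y).
\]
In particular, every map $f:X\to\F^{N\times N}$ satisfies
\[
\E_{x,y}\rk(f(x)-f(y))\le\frac2\gamma\,\E_{x\sim y}\rk(f(x)-f(y)).
\]
\end{theorem}

We would like to apply \eqref{eq:hilbert} to the orthogonal projections onto the $U_x$. The difficulty is that subspaces with trivial intersection can make very small angles, so their projections can be close. We first show that a change of basis removes this problem for families that do not concentrate on any subspace. We then split an arbitrary family into two such families.

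\begin{definition}
A family $(U_x)_{x\in X}$ of subspaces of $V$ is \textbf{diffuse} if
\[
\E_x\dim(U_x\cap T)\le\tfrac12\dim T\qquad\text{for every subspace }T\subseteq V.
\]
\end{definition}

The next lemma is a one-sided form of the scaling theorems of Barthe \cite{ba98} and Forster \cite{fo02}. Its compactness argument is like the one used for Brascamp--Lieb constants in \cite{be08}.

\begin{lemma}\label{lem:scaling}
Let $(U_x)$ be a diffuse family in $\C^N$, and let $\frac12<c<1$. There is $g\in\mathrm{GL}_N(\C)$ such that the orthogonal projections $P_x$ onto $gU_x$ satisfy $\E_xP_x\preceq cI$.
\end{lemma}

\begin{proof}
Let $B_x$ be a matrix whose columns form a basis of $U_x$. For a positive definite Hermitian matrix $Q$ put
\[
\varphi(Q)=\E_x\log\det(B_x^*QB_x)-c\log\det Q+\tr Q,
\]
where logarithms are natural and an empty determinant equals $1$.

We claim that $\varphi$ attains its infimum. Take a minimizing sequence $Q_\nu$ with $\varphi(Q_\nu)\le\varphi(I)$. Write $Q_\nu=u_\nu\operatorname{diag}(\lambda_1,\dots,\lambda_N)u_\nu^*$, where $u_\nu$ is unitary and the eigenvalues $\lambda_1\le\dots\le\lambda_N$ depend on $\nu$. Passing to a subsequence, assume that $u_\nu\to u$. Let $I_x$ be the pivot set of $U_x$ with respect to the columns of $u$, and let $\theta_i$ be the proportion of those $x$ for which $i\in I_x$. By Lemma \ref{lem:pivot}(1) and diffuseness,
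\begin{equation}\label{eq:theta}
\theta_1+\dots+\theta_j\le j/2\qquad\text{for all }j.
\end{equation}
By Lemma \ref{lem:pivot}(2), the minor of $u^*B_x$ on the rows $I_x$ is nonzero. The same minor of $u_\nu^*B_x$ is therefore bounded away from zero for large $\nu$. All terms in the Cauchy--Binet expansion of $\det(B_x^*Q_\nu B_x)$ are nonnegative, and keeping one of them gives
\[
\det(B_x^*Q_\nu B_x)\ge\delta\prod_{i\in I_x}\lambda_i
\]
for all $x$ and all large $\nu$, with a fixed $\delta>0$.

Put $t_i=\max(0,-\log\lambda_i)$. This sequence is nonnegative and nonincreasing, so \eqref{eq:theta} and summation by parts give $\sum_i\theta_it_i\le\frac12\sum_it_i$. We also have $\log\lambda_i\le\frac12\lambda_i-t_i$. Hence
\[
\varphi(Q_\nu)\ge\log\delta-\sum_i\theta_it_i-c\sum_i\log\lambda_i+\sum_i\lambda_i
\ge\log\delta+\Big(c-\frac12\Big)\sum_it_i+\frac12\sum_i\lambda_i .
\]
The eigenvalues thus stay in a compact subset of $(0,\infty)$. A subsequence of $Q_\nu$ converges to a positive definite minimizer $Q$, which proves the claim.

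The derivative of $\varphi$ at $Q$ vanishes in every Hermitian direction, that is,
\[
\E_x\,B_x(B_x^*QB_x)^{-1}B_x^*-cQ^{-1}+I=0 .
\]
Multiply on both sides by $g=Q^{1/2}$. The matrix $gB_x(B_x^*QB_x)^{-1}B_x^*g$ is the orthogonal projection onto $gU_x$, so $\E_xP_x=cI-Q\preceq cI$.
\end{proof}

\begin{lemma}\label{lem:diffuse}
Let $K$ be as in Theorem \ref{thm:poincare}. Every diffuse family $(U_x)_{x\in X}$ in a complex vector space satisfies
\[
\E_x\dim U_x\le\frac1\gamma\,\E_{x\sim y}\,\rho(U_x,U_y).
\]
\end{lemma}

\begin{proof}
Fix $\frac12<c<1$, take the projections $P_x$ from Lemma \ref{lem:scaling}, and put $\bar P=\E_xP_x$. We use the Frobenius norm. Since $0\preceq\bar P\preceq cI$,
\[
\E_x\|P_x-\bar P\|^2=\tr\bar P-\tr\bar P^2\ge(1-c)\tr\bar P=(1-c)\,\E_x\dim U_x .
\]
Let $R$ be the orthogonal projection onto $gU_x\cap gU_y$. Then $P_x-R$ and $P_y-R$ are orthogonal projections whose product with $R$ is zero. Therefore
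\[
\tr(P_xP_y)=\tr R+\tr\big((P_x-R)(P_y-R)\big)\ge\dim(U_x\cap U_y),
\]
and so $\|P_x-P_y\|^2\le\rho(U_x,U_y)$. Apply \eqref{eq:hilbert} to the $P_x$ and let $c$ tend to $\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poincare}]
The subspaces are defined over a finitely generated subfield of $\F$, and such a field embeds into $\C$. Field extensions preserve dimensions of sums and intersections, so we may assume that $\F=\C$. Put $V=\C^N$.

Choose a subspace $W\subseteq V$ that minimizes $\E_x\rho(U_x,W)$. It exists because this function takes finitely many values. Define
\[
U_x'=(U_x+W)/W\subseteq V/W,\qquad U_x''=(U_x\cap W)^\perp\subseteq W^*,
\]
where $\perp$ denotes the annihilator in $W^*$. Then
\begin{equation}\label{eq:split}
\rho(U_x,W)=\dim U_x'+\dim U_x''.
\end{equation}

We check that both new families are diffuse. A subspace of $V/W$ has the form $T=W_1/W$ with $W\subseteq W_1$. Since $(U_x+W)\cap W_1=(U_x\cap W_1)+W$, we have $\dim(U_x'\cap T)=\dim(U_x\cap W_1)-\dim(U_x\cap W)$. Thus
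\[
\rho(U_x,W_1)-\rho(U_x,W)=\dim T-2\dim(U_x'\cap T).
\]
A subspace of $W^*$ has the form $T=W_0^\perp$ with $W_0\subseteq W$. Here $U_x''\cap T$ is the annihilator of $(U_x\cap W)+W_0$, so its dimension is $\dim T-\dim(U_x\cap W)+\dim(U_x\cap W_0)$. Thus
\[
\rho(U_x,W_0)-\rho(U_x,W)=\dim T-2\dim(U_x''\cap T).
\]
In both identities the left side has nonnegative average, by the choice of $W$. So $(U_x')$ and $(U_x'')$ are diffuse.

The image of $U_x\cap U_y$ in $V/W$ lies in $U_x'\cap U_y'$, so
\[
\dim(U_x\cap U_y)\le\dim(U_x'\cap U_y')+\dim(U_x\cap U_y\cap W).
\]
Moreover $\dim U_x=\dim U_x'+\dim(U_x\cap W)$ and $\rho(U_x'',U_y'')=\rho(U_x\cap W,U_y\cap W)$. It follows that
\begin{equation}\label{eq:contract}
\rho(U_x',U_y')+\rho(U_x'',U_y'')\le\rho(U_x,U_y).
\end{equation}
Apply Lemma \ref{lem:diffuse} to both families and add the results. By \eqref{eq:split} and \eqref{eq:contract},
\[
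\E_x\,\rho(U_x,W)\le\frac1\gamma\,\E_{x\sim y}\,\rho(U_x,U_y).
\]
The triangle inequality through $W$ gives the first assertion, and \eqref{eq:graph} gives the second.
\end{proof}

\section{A sharp lower bound using expanders}\label{sec:expanders}

We now take $K$ to be the random walk on a sparse graph.

\begin{theorem}\label{thm:char0}
Let $\F$ have characteristic zero. Let $G$ be a $3$-regular graph on $n\ge6$ vertices with spectral gap $\gamma>0$, equipped with its path metric. Then
\[
c_\F(G)\ge\frac\gamma4\log_2\frac n6 .
\]
Consequently $R_\F(n)=\Theta(\log n)$.
\end{theorem}

\begin{proof}
A ball of radius $r$ in $G$ has fewer than $3\cdot2^r$ vertices. Taking $r=\lfloor\log_2(n/6)\rfloor$, we see that at least half of all ordered pairs are at distance greater than $\log_2(n/6)$. If $f$ is an embedding with scale $s$ and distortion $\alpha$, Theorem \ref{thm:poincare} gives
\[
\frac s2\log_2\frac n6\le\E_{x,y}\rk(f(x)-f(y))\le\frac2\gamma\,\alpha s .
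\]
This is the first claim. The second follows from Theorems \ref{thm:expanders} and \ref{thm:bourgain}, because $R_\F(n)$ is nondecreasing in $n$.
\end{proof}

\section{A lower bound over every field using weighted flags}\label{sec:tori}

In this section $\F$ is arbitrary. We replace Theorem \ref{thm:poincare} by an inequality of the type called metric cotype in \cite{me08}.

\begin{theorem}\label{thm:cotype}
Let $G$ be a finite abelian group, let $h_1,\dots,h_k\in G$, and let $m\ge1$ be an integer. For every family $(U_x)_{x\in G}$ of subspaces of $V=\F^N$,
\[
\sum_{j=1}^k\E_x\,\rho(U_{x+2mh_j},U_x)\le4(k+m^2)\,\E_{x,\varepsilon}\,\rho(U_{x+\varepsilon_1h_1+\dots+\varepsilon_kh_k},U_x),
\]
where $\varepsilon$ is uniform in $\{-1,1\}^k$.
\end{theorem}

The proof joins two known ideas. The first is that the subspaces of $V$ lie in a space of nonpositive curvature, the orthoscheme complex \cite{ha16,ch20}. The second is the martingale argument of Eskenazis, Mendel and Naor \cite{es19} for such spaces. What connects them to our problem is that the \emph{squared} distance between two subspaces in this complex is $\rho$. We prove everything that is needed.

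\begin{definition}
A \textbf{weighted flag} in $V$ is a family $\Phi=(\Phi_s)_{0<s\le1}$ of the form
\[
\Phi_s=\spn\{b_i:w_i\ge s\},
\]
where $b$ is a basis of $V$ and $w\in[0,1]^N$. We say that $b$ is \textbf{adapted} to $\Phi$, with weights $w$. For two weighted flags put
\[
\langle\Phi,\Psi\rangle=\int_0^1\!\!\int_0^1\dim(\Phi_s\cap\Psi_t)\,ds\,dt,\qquad
D(\Phi,\Psi)=\langle\Phi,\Phi\rangle+\langle\Psi,\Psi\rangle-2\langle\Phi,\Psi\rangle .
\]
\end{definition}

A basis $b$ is adapted to $\Phi$ as soon as every $\Phi_s$ is spanned by a subset of it. The weight of $b_i$ is then the largest $s$ with $b_i\in\Phi_s$, or $0$ if there is none. If one basis is adapted to both $\Phi$ and $\Psi$, with weights $w$ and $w'$, then $\langle\Phi,\Psi\rangle=\sum_iw_iw_i'$, and so
\begin{equation}\label{eq:flat}
D(\Phi,\Psi)=\|w-w'\|^2 .
\end{equation}
We identify a subspace $U$ with the constant family $\Phi_s=U$. Then $D(U,W)=\rho(U,W)$.

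For an ordered basis $e$ define
\[
\pi_e(\Phi)=\int_0^1\mathbf 1_{I_e(\Phi_s)}\,ds\in\R^N .
\]
If $e$ is adapted to $\Phi$, this is the vector of weights.

\begin{lemma}\label{lem:flags}
Let $\Phi,\Psi$ be weighted flags.
\begin{enumerate}
\item Some basis is adapted to both.
\item For every ordered basis $e$ we have $\|\pi_e(\Phi)-\pi_e(\Psi)\|^2\le D(\Phi,\Psi)$. Equality holds if $e$ is adapted to $\Phi$ with nonincreasing weights.
\item The function $\sqrt D$ satisfies the triangle inequality.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $e$ be adapted to $\Phi$ with nonincreasing weights, so that each $\Phi_s$ is some $E_j$. The spaces $\Psi_t$, together with $V$, form a finite chain. For each $j$, take the smallest member of the chain having $j$ as a pivot, and choose in it a vector $b_j$ with pivot $j$. Then $b_1,\dots,b_j$ is a basis of $E_j$. The vectors $b_j$ with $j\in I_e(\Psi_t)$ lie in $\Psi_t$, and there are $\dim\Psi_t$ of them. So $b$ is adapted to both flags.

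(2) By Lemma \ref{lem:pivot}(3),
\[
\pi_e(\Phi)\cdot\pi_e(\Psi)=\int_0^1\!\!\int_0^1|I_e(\Phi_s)\cap I_e(\Psi_t)|\,ds\,dt\ge\langle\Phi,\Psi\rangle ,
\]
with equality if $\Phi=\Psi$ or if each $\Phi_s$ is some $E_j$. Expanding the squared norm gives the claim.

(3) By (2), $\sqrt{D(\Phi,\Psi)}=\max_e\|\pi_e(\Phi)-\pi_e(\Psi)\|$.
\end{proof}

For each unordered pair $\Phi,\Psi$ fix a basis adapted to both, with weights $w,w'$. Let $\midp(\Phi,\Psi)$ be the weighted flag with the same basis and weights $(w+w')/2$.

\begin{lemma}\label{lem:mid}
All weighted flags $Z,\Phi,\Psi,\Phi',\Psi'$ satisfy
\begin{align}
D(Z,\midp(\Phi,\Psi))&\le\tfrac12D(Z,\Phi)+\tfrac12D(Z,\Psi)-\tfrac14D(\Phi,\Psi),\label{eq:cn}\\
D(\midp(\Phi,\Psi),\midp(\Phi',\Psi'))&\le\tfrac12D(\Phi,\Phi')+\tfrac12D(\Psi,\Psi').\label{eq:convex}
\end{align}
\end{lemma}

\begin{proof}
Put $M=\midp(\Phi,\Psi)$. Let $e$ be the basis defining $M$, ordered so that the weights of $M$ are nonincreasing, and put $z=\pi_e(Z)$. The equality case of Lemma \ref{lem:flags}(2) and the parallelogram law give
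\[
D(Z,M)=\Big\|z-\frac{w+w'}2\Big\|^2=\tfrac12\|z-w\|^2+\tfrac12\|z-w'\|^2-\tfrac14\|w-w'\|^2 .
\]
Here $w=\pi_e(\Phi)$ and $w'=\pi_e(\Psi)$. So \eqref{eq:cn} follows from Lemma \ref{lem:flags}(2) and \eqref{eq:flat}.

Next put $M'=\midp(\Phi,\Psi')$. By \eqref{eq:flat}, $D(M',\Phi)=\frac14D(\Phi,\Psi')$. Two applications of \eqref{eq:cn} give
\begin{align*}
D(M',M)&\le\tfrac18D(\Phi,\Psi')+\tfrac12D(\Psi,M')-\tfrac14D(\Phi,\Psi),\\
D(\Psi,M')&\le\tfrac12D(\Phi,\Psi)+\tfrac12D(\Psi,\Psi')-\tfrac14D(\Phi,\Psi').
\end{align*}
Together they yield $D(M,M')\le\frac14D(\Psi,\Psi')$. In the same way $M''=\midp(\Phi',\Psi')$ satisfies $D(M',M'')\le\frac14D(\Phi,\Phi')$. By Lemma \ref{lem:flags}(3) we have $D(M,M'')\le2D(M,M')+2D(M',M'')$, which proves \eqref{eq:convex}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cotype}]
Define maps $F_k,\dots,F_0$ from $G$ to weighted flags by
\[
F_k(x)=U_x,\qquad F_{j-1}(x)=\midp\big(F_j(x+h_j),F_j(x-h_j)\big).
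\]
By \eqref{eq:convex} and translation invariance of the average, for every $h\in G$ and $1\le j\le k$,
\begin{equation}\label{eq:monotone}
\E_xD\big(F_{j-1}(x+h),F_{j-1}(x)\big)\le\E_xD\big(F_j(x+h),F_j(x)\big).
\end{equation}
Put $S_j=\varepsilon_1h_1+\dots+\varepsilon_jh_j$ and $S_0=0$, and set
\[
a_j=\E_{x,\varepsilon}D\big(U_x,F_j(x+S_j)\big),\qquad
\beta_j=\Big(\E_xD\big(F_0(x+2h_j),F_0(x)\big)\Big)^{1/2}.
\]
Apply \eqref{eq:cn} with $Z=U_x$ to the two flags $F_j(x+S_{j-1}\pm h_j)$, and average. Using \eqref{eq:monotone} we obtain
\[
a_{j-1}\le a_j-\tfrac14\,\E_xD\big(F_j(x+2h_j),F_j(x)\big)\le a_j-\tfrac14\beta_j^2 .
\]
Summing over $j$ gives $a_0+\frac14\|\beta\|^2\le a_k$.

Now join $U_x$ to $U_{x+2mh_j}$ through the flags $F_0(x),F_0(x+2h_j),\dots,F_0(x+2mh_j)$. Lemma \ref{lem:flags}(3) and Minkowski's inequality give
\[
\big(\E_x\,\rho(U_{x+2mh_j},U_x)\big)^{1/2}\le2\sqrt{a_0}+m\beta_j .
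\]
By the triangle inequality in $\R^k$ and the Cauchy--Schwarz inequality,
\[
\sum_{j=1}^k\E_x\,\rho(U_{x+2mh_j},U_x)\le\big(2\sqrt{ka_0}+m\|\beta\|\big)^2\le4(k+m^2)\Big(a_0+\tfrac14\|\beta\|^2\Big).
\]
This is at most $4(k+m^2)a_k$, and $a_k$ is the average on the right side of the theorem.
\end{proof}

Let $T_m=(\Z/4m\Z)^{m^2}$, where the distance between two points is the largest cyclic distance between corresponding coordinates.

\begin{theorem}\label{thm:allfields}
Let $\F$ be any field. For every $f:T_m\to\F^{N\times N}$ there are points $x,y$ at distance $2m$ with
\begin{equation}\label{eq:eight}
\rk(f(x)-f(y))\le8\max_{d(u,v)=1}\rk(f(u)-f(v)).
\end{equation}
They can be chosen to differ in a single coordinate. Consequently $c_\F(T_m)\ge m/4$, and
\[
R_\F(n)\ge(1-o(1))\sqrt{\frac{\ln n}{8\ln\ln n}} .
\]
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:cotype} to the graphs of the matrices $f(x)$, with $k=m^2$ and the standard generators $h_j$. Then $4(k+m^2)=8k$. The point $x+2mh_j$ is at distance $2m$ from $x$, and $x+\sum_j\varepsilon_jh_j$ is at distance $1$ from $x$. Some pair $(x,j)$ contributes at most the average, which gives \eqref{eq:eight}.

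An embedding with scale $s$ and distortion $\alpha$ therefore satisfies $2ms\le8\alpha s$. Finally, the largest $m$ with $(4m)^{m^2}\le n$ satisfies $m^2=(2+o(1))\ln n/\ln\ln n$.
\end{proof}

The same inequality excludes coarse embeddings, which are much weaker than embeddings of bounded distortion.

\begin{corollary}\label{cor:coarse}
Let $\omega_1,\omega_2:[0,\infty)\to[0,\infty)$, with $\omega_1(t)\to\infty$ as $t\to\infty$. There is a finite metric space $(M,d)$ such that no map $f$ from $M$ to matrices over any field satisfies, for some $s>0$,
\[
\omega_1(d(x,y))\le s\rk(f(x)-f(y))\le\omega_2(d(x,y))\qquad\text{for all }x\ne y.
\]
\end{corollary}

\begin{proof}
Take $M=T_m$ with $\omega_1(2m)>8\omega_2(1)$, and use \eqref{eq:eight}.
\end{proof}

For the spaces $\ell_p^d$ the bound is sharp in every characteristic.

\begin{corollary}\label{cor:lp}
Let $\F$ be any field and $d\ge2$. Then $c_\F(\ell_p^d)=1$ for $1\le p\le2$, and
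\[
\tfrac1{26}\,d^{1/2-1/p}\le c_\F(\ell_p^d)\le d^{1/2-1/p}\qquad\text{for }2\le p\le\infty .
\]
\end{corollary}

\begin{proof}
For $1\le p\le2$, finite subsets of $\ell_p$ embed isometrically into $\ell_1$ (see \cite{de97}). For $p\ge2$, the identity map $\ell_p^d\to\ell_2^d$ has distortion $d^{1/2-1/p}$. So the upper bounds follow from Proposition \ref{prop:l1}.

For the lower bound let $m=\lfloor\sqrt{d/2}\rfloor\ge\sqrt{d/8}$. Map $T_m$ injectively into $\R^{2m^2}\subseteq\R^d$ by replacing each coordinate $x_j$ with $(\cos\frac{\pi x_j}{2m},\sin\frac{\pi x_j}{2m})$. Points at distance $1$ go to points at $\ell_p$ distance at most $\frac\pi{2m}m^{2/p}$. The points $x,y$ in \eqref{eq:eight} go to points at $\ell_p$ distance at least $\sqrt2$. Hence
\[
c_\F(\ell_p^d)\ge\frac{\sqrt2}{4\pi}\,m^{1-2/p}\ge\frac1{8\pi}\,d^{1/2-1/p},
\]
and $8\pi<26$.
\end{proof}

\section{Comparison with the previous bounds}\label{sec:comparison}

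Table \ref{tab:comparison} places the results next to the classical ones for $\ell_1$. By Proposition \ref{prop:l1}, a lower bound for the rank metric is also one for $\ell_1$. Theorem \ref{thm:char0} thus extends the expander lower bound of Linial, London and Rabinovich \cite{li95} from diagonal matrices to all matrices in characteristic zero.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|c|l|}
\hline
Target & Upper bound \cite{bo85} & Lower bound\\
\hline
$\ell_1$ & $O(\log n)$ & $\Omega(\log n)$, \cite{li95}\\
\hline
Rank, characteristic $0$ & $O(\log n)$ & $\Omega(\log n)$, Theorem \ref{thm:char0}\\
\hline
Rank, any field & $O(\log n)$ & $\Omega(\sqrt{\log n/\log\log n})$, Theorem \ref{thm:allfields}\\
\hline
\end{tabular}
\caption{Worst distortion of a metric space with $n$ points. The dimension of the target is unrestricted.}\label{tab:comparison}
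\end{table}

The closest precedents for Section \ref{sec:heart} also work in characteristic zero. Lubotzky and Zelmanov \cite{lu08} pass from subspaces to orthogonal projections in order to obtain dimension expanders from irreducible unitary representations. Barak, Dvir, Wigderson and Yehudayoff \cite{ba11} use scaling to bound the rank of design matrices. Theorem \ref{thm:poincare} assumes no group action, irreducibility or general position, because splitting at the minimizing subspace $W$ makes such hypotheses unnecessary. As for Section \ref{sec:tori}, the orthoscheme complex was applied to a different rank problem by Hamada and Hirai \cite{ha21}.

The restriction on the characteristic in Theorem \ref{thm:poincare} cannot be removed. The counterexample uses the Hankel matrices familiar from syndrome decoding of Reed--Solomon codes.

\begin{proposition}\label{prop:hankel}
Let $\F$ have characteristic $p>0$, and let $k\ge1$. There are a finite set $X$, a symmetric stochastic matrix on $X$ with spectral gap at least $\frac12$, and a nonconstant map $f$ from $X$ to matrices over $\F$, such that
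\[
\E_{x,y}\rk(f(x)-f(y))\ge\frac{3k}4\,\E_{x\sim y}\rk(f(x)-f(y)).
\]
\end{proposition}

\begin{proof}
Take $q=p^r\ge4k$ and $X=\F_q^{2k-1}$. One step of the walk adds the vector $\lambda(1,a,\dots,a^{2k-2})$, with $\lambda,a\in\F_q$ uniform and independent. The additive characters of $X$ are eigenvectors. They are indexed by the polynomials over $\F_q$ of degree at most $2k-2$, and the eigenvalue is the proportion of elements of $\F_q$ at which the polynomial vanishes. So the gap is at least $1-(2k-2)/q\ge\frac12$.

Put $H(x)=(x_{i+j})_{0\le i,j<k}$. One step changes $H(x)$ by the matrix $\lambda(a^ia^j)_{i,j}$, which has rank at most $1$. On the other hand, $\det H(x)$ is a nonzero polynomial of degree $k$. By the Schwartz--Zippel lemma, $H(x)-H(y)$ has rank $k$ with probability at least $1-k/q\ge\frac34$ when $x$ and $y$ are independent.

Let $f(x)$ be the matrix of $H(x)$ as an $\F_p$-linear map, regarded as a matrix over $\F$. This multiplies all rank distances by $r$.
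\end{proof}

\begin{remark}
By \eqref{eq:hilbert}, the same examples show that in positive characteristic the square root of the rank metric does not embed into Hilbert space with bounded distortion. So Theorem \ref{thm:cotype} cannot be obtained from such an embedding.
\end{remark}

\section{Conclusions}\label{sec:conclusions}

The rank metric is not universal over any field, even in the coarse sense (Theorem \ref{thm:allfields} and Corollary \ref{cor:coarse}). In characteristic zero the worst distortion of $n$ points is $\Theta(\log n)$, and expanders attain it (Theorem \ref{thm:char0}). Over every field the distortion of $\ell_p^d$ is now known up to an absolute constant (Corollary \ref{cor:lp}).

In positive characteristic the order of $R_\F(n)$ remains between $\sqrt{\log n/\log\log n}$ and $\log n$. Proposition \ref{prop:hankel} shows that a spectral gap alone does not give a Poincar\'e inequality there. Its graphs have unbounded degree, and we do not know whether some family of bounded-degree expanders satisfies such an inequality over every field.

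\end{document}
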